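\documentclass{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}[1]{\medskip\noindent{\it #1.}\ }
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Chevet's inequality for log-concave Ensembles of random matrices and restricted isometries on arbitrary sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Chevet's two-sided formula for the norm of a Gaussian matrix
holds, with absolute constants, for every log-concave matrix with
exchangeable rows, acting from an arbitrary normed space into a symmetric
one. It follows from a uniform comparison of weak and strong parameters,
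valid for any centered log-concave vector and any compact group preserving
its law, which extends a Gaussian theorem of Fernique. As an application we
obtain the Restricted Isometry Property on arbitrary subsets of the sphere
for matrices with i.i.d.\ isotropic log-concave rows.
\end{abstract}

\noindent{\bf Introduction}
\smallskip

This note determines, up to absolute constants, the operator norms of a large
class of log-concave random matrices, and deduces a restricted isometry
theorem for arbitrary sets.

Let $\Gamma$ be an $n\times N$ random matrix with rows $Y_1,\ldots,Y_n$. For
$T\subset S^{N-1}$ put
\[
\delta_T=\sup_{t\in T}\Big|\frac1n|\Gamma t|^2-1\Big| .
\]
When $T$ is the set $U_m$ of $m$-sparse unit vectors, this is the Restricted
Isometry Property (RIP) parameter of Cand\`es and Tao \cite{CT}, which governs
the reconstruction of sparse signals. Other hypotheses on the signal, such as
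low rank or sparsity in a dictionary, lead to other sets $T$.

We write $|\cdot|$ for the Euclidean norm and for cardinality, and
$\|\xi\|_p=(\E|\xi|^p)^{1/p}$. The non-increasing rearrangement of $(|y_i|)$
is $(y_i^*)$, and $|y|_{(k)}^2=\sum_{i\le k}(y_i^*)^2$. A norm $\|\cdot\|_E$
on $\R^n$ is {\em symmetric} if it is invariant under permutations and sign
changes of the coordinates. Its unit ball is $B_E$ and its dual is $E^*$. A
random vector, or matrix, is {\em log-concave} if it has a log-concave density
on some affine subspace, and {\em isotropic} if it is centered with identity
covariance. The letters $C,c,C_1,\ldots$ stand for positive absolute constants.

Adamczak, Lata{\l}a, Litvak, Pajor and Tomczak-Jaegermann \cite{A1,A2}
approached the RIP for independent isotropic log-concave rows through the
parameter
\[
\Gamma_k(T)=\sup_{t\in T}|\Gamma t|_{(k)} .
\]
They proved uniform versions of Paouris' inequality \cite{Pa} and used them to
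bound $\Gamma_{k,m}=\Gamma_k(U_m)$, losing a factor $\sqrt{\log\log 3m}$
against the worst case. This parameter is an instance of the operator norm
\[
\|\Gamma\|_{T,E}=\sup_{t\in T}\|\Gamma t\|_E
=\sup_{t\in T,\ s\in B_{E^*}}\la\Gamma t,s\ra ,
\]
where $T\subset\R^N$ is bounded and $E$ is symmetric. Freezing one of the two
indices gives two obvious lower bounds for $\E\|\Gamma\|_{T,E}$:
\begin{equation}\label{ab}
a=\sup_{t\in T}\E\|\Gamma t\|_E,\qquad
b=\sup_{s\in B_{E^*}}\E\sup_{t\in T}|\la\Gamma t,s\ra| .
\end{equation}
Chevet's theorem \cite{Ch} says that for a standard Gaussian matrix
$\E\|\Gamma\|_{T,E}$ is of order $a+b$.

Lata{\l}a and Strzelecka obtained two-sided estimates of this kind for i.i.d.\
Weibull entries \cite{LS1}, and for $\ell_p\to\ell_q$ norms when the entries
are i.i.d.\ with regular moments \cite{LS2}. For dependent entries less is
known. An upper bound in terms of exponential processes holds for isotropic
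unconditional log-concave matrices, and it fails for general isotropic ones
\cite{A3}. For i.i.d.\ log-concave rows, $\ell_p\to\ell_q$ norms were
estimated in \cite{St} up to logarithms. Similarly, $\delta_T$ was bounded for
general $T$ when the rows are subgaussian \cite{MPT} or unconditional and
log-concave \cite{MP}.

Recently Zhang \cite[Theorem 1.1]{Z} extended Paouris' inequality to all norms:
if $X$ is log-concave, $V$ is a bounded set and $p\ge1$, then
\begin{equation}\label{zhang}
\Big\|\sup_{v\in V}|\la X,v\ra|\Big\|_p\le
\E\sup_{v\in V}|\la X,v\ra|+C\sup_{v\in V}\|\la X,v\ra\|_p .
\end{equation}
This controls one norm at a time, or $e^p$ of them by a union bound. To handle
all $s\in B_{E^*}$ at once we use the following lemma. It says that indices may
be optimized one at a time, provided they are independent of each other. They
may depend on $X$ in any way.

\begin{lemma}\label{key}
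Let $X$ be a centered log-concave vector in $\R^d$ and let $(v_l)$ be vectors in
$\R^d$ indexed by a product $\mathcal L_1\times\cdots\times\mathcal L_r$ of
finite sets. Put
\[
w_j=\max_{(l_i)_{i\ne j}}\ \E\max_{l_j}\la X,v_{(l_1,\ldots,l_r)}\ra .
\]
Let $L=(L_1,\ldots,L_r)$ be a random index, defined on the same probability
space as $X$, such that $L_1,\ldots,L_r$ are independent. Then for all
$\alpha_1,\ldots,\alpha_r>0$ with $\sum_j\alpha_j<1$,
\[
\E\la X,v_L\ra\le\frac1{1-\sum_j\alpha_j}\sum_{j=1}^r
\Big(\frac1{\alpha_j}-1\Big)w_j .
\]
\end{lemma}

The proof fixes the law of the index and puts a price on its mutual information
with $X$. This point of view comes from \cite{Li,HWW,Z}. One ingredient,
Lemma~\ref{stab} below, is a reformulation of Zhang's interpolation and
resampling argument. The new step is to apply it to each index conditionally on
the others, at a joint optimum, where independence allows the error terms to be
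absorbed.

\bigskip
\noindent{\bf Main results}
\smallskip

A symmetry of the law of $X$ makes the maximizing indices independent. This
gives a uniform Paouris-type inequality for arbitrary norms, in which the weak
parameter is the supremum of a scalar process.

\begin{theorem}\label{group}
Let $X$ be a centered log-concave vector in $\R^d$, and let $G$ be a compact
group of linear maps such that $gX$ has the law of $X$ for every $g\in G$. For a
bounded set $T\subset\R^d$ put
\[
A=\E\sup_{t\in T}\la X,t\ra,\qquad B=\sup_{t\in T}\E\sup_{g\in G}\la gX,t\ra .
\]
Then
\[
\max(A,B)\le\E\sup_{g\in G}\sup_{t\in T}\la gX,t\ra\le6(A+B).
\]
For every $0<\eps<1$ the right hand side may be replaced by
\[
(1-\eps)^{-2}\max(A,B)+2\eps^{-3}\min(A,B).
\]
\end{theorem}

Thus the lower bound is asymptotically exact when one of $A,B$ dominates the
other. For Gaussian Fourier series with vector coefficients, a bound by
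$C(A+B)$ is a theorem of Fernique \cite{F}. He asked whether it holds for random
signs, and Bednorz and Lata{\l}a \cite{BL} deduced this from their solution of
the Bernoulli conjecture. By the contraction principle, their answer is the case
of Theorem~\ref{group} in which $X$ is uniform on a polydisc and $G$ acts
diagonally by characters.

Our main theorem is Chevet's formula for log-concave Ensembles. The rows of
$\Gamma$ are {\em exchangeable} if permuting them does not change the law of
$\Gamma$. Independent copies of an arbitrary log-concave vector are the basic
example, but neither independence nor isotropy nor unconditionality is assumed.

\begin{theorem}\label{chevet}
Let $\Gamma$ be an $n\times N$ log-concave random matrix with exchangeable rows.
Let $T\subset\R^N$ be bounded, let $\|\cdot\|_E$ be a symmetric norm on $\R^n$,
and define $a,b$ by (\ref{ab}). Then
\[
\max(a,b)\le\E\|\Gamma\|_{T,E}\le C(a+b).
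\]
More generally, for $p\ge1$ and
$\sigma(p)=\sup_{t\in T,\,s\in B_{E^*}}\|\la\Gamma t,s\ra\|_p$,
\[
\max(a,b,\sigma(p))\le\big(\E\|\Gamma\|_{T,E}^p\big)^{1/p}\le C(a+b+\sigma(p)).
\]
\end{theorem}

The estimate is sharp for each distribution, each set and each norm. Neither
hypothesis on $\Gamma$ can be dropped, even for the spectral norm of a square
matrix. A diagonal Gaussian matrix is log-concave and has $a,b\le1$, while its
norm is of order $\sqrt{\log n}$. If the rows are i.i.d.\ and uniform on
$\{\pm e_1,\ldots,\pm e_n\}$, then again $a,b\le 1$, while the norm is of order
$\sqrt{\log n/\log\log n}$.

In the isotropic case the two parameters are easy to bound. Put
$R(T)=\sup_{t\in T}|t|$, $\mathbf l_n=(\log(en/i))_{i\le n}$, and
\[
\omega_k(T)=\sup_{s\in S^{k-1}}\E\sup_{t\in T}
\Big|\Big\la\sum_{i=1}^ks_iY_i,t\Big\ra\Big| .
\]

\begin{corollary}\label{iso}
Let $\Gamma$ be isotropic and log-concave in $\R^{nN}$, with exchangeable rows.
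Then for every bounded $T$ and $k\le n$,
\[
\omega_k(T)\le\E\Gamma_k(T)\le C\big(\omega_k(T)+R(T)\sqrt k\log(en/k)\big).
\]
If $E$ and $F$ are symmetric norms on $\R^n$ and $\R^N$, then
\[
\E\|\Gamma\colon F\to E\|\le
C\big(R(B_F)\|\mathbf l_n\|_E+R(B_{E^*})\|\mathbf l_N\|_{F^*}\big).
\]
\end{corollary}

The second bound is the Chevet type inequality of \cite{A3} for symmetric norms,
with exchangeability of the rows in place of unconditionality. For $T=U_m$ the
corollary and (\ref{zhang}) remove, in this setting, the iterated logarithm from
the estimate of $\Gamma_{k,m}$ in \cite{A1}.

Since $T$ is arbitrary, Theorem~\ref{chevet} can be applied to all increments of
a chaining. This gives the RIP on any set.

\begin{theorem}\label{rip}
Let the rows of $\Gamma$ be independent copies of an isotropic log-concave
vector, let $T\subset S^{N-1}$, and let $W\ge\max(\omega_n(T),1)$. Then with
probability at least $1-e^{-W}$,
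\[
\delta_T\le C\Big(\frac W{\sqrt n}+\frac{W^2}n\Big).
\]
Conversely, $\E\delta_T\ge\omega_n(T)^2/n-1$.
\end{theorem}

So for every such Ensemble, $\delta_T$ is of order at most one exactly when
$\omega_n(T)$ is of order at most $\sqrt n$. For subgaussian rows $\omega_n(T)$
is bounded by a multiple of the Gaussian width of $\pm T$ \cite{T}, and for
unconditional rows by a multiple of its exponential width \cite{L}. These are
the parameters of \cite{MPT} and \cite{MP}.

We mention two limitations. Unlike \cite{A1}, we do not treat independent rows
with different laws. Also, the term $W/\sqrt n$ is of the right order for
Gaussian rows, but we do not claim a matching lower bound for each distribution.

\bigskip
\noindent{\bf Proofs}
\smallskip

We use two standard consequences of Borell's lemma \cite{Bo}. If $\xi$ is a real
log-concave variable and $p\ge q\ge1$, then
\begin{equation}\label{borell}
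\|\xi\|_p\le C\frac pq\|\xi\|_q,
\qquad\mbox{and}\qquad
\PP(|\xi|>u)\le e^{-p}\ \Longrightarrow\ \|\xi\|_p\le Cu .
\end{equation}
Relative entropy is denoted by $H(\cdot\,|\,\cdot)$ and mutual information by
$I(\cdot\,;\cdot)$. We also use displacement convexity (\cite{Mc}, see
\cite[Theorem 9.4.11]{AGS}). If $\mu$ is log-concave and $P_0,P_1$ have bounded
densities with respect to $\mu$, then there is a coupling $X_0\sim P_0$,
$X_1\sim P_1$ such that, for $0<\theta<1$, the law $P_\theta$ of
$(1-\theta)X_0+\theta X_1$ satisfies
\begin{equation}\label{dc}
H(P_\theta|\mu)\le(1-\theta)H(P_0|\mu)+\theta H(P_1|\mu).
\end{equation}

Let $\mu$ be a centered log-concave law. Fix a probability $\rho$ on a finite set
$\mathcal L$ and vectors $(v_l)_{l\in\mathcal L}$. Let $\nu$ have a bounded
density with respect to $\mu$, and let $\tau\ge0$. A coupling of $X\sim\nu$ and
$L\sim\rho$ is called {\em $\tau$-optimal} if it maximizes
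\[
\E\la X,v_L\ra-\tau I(L;X).
\]
Such couplings exist. Indeed, the vectors of conditional probabilities
$(\PP(L=l\,|\,X=\cdot))_l$ form a weakly compact convex subset of
$L_2(\nu)^{\mathcal L}$, on which the functional is concave and norm continuous.

For $\nu=\mu$, let $\Phi(\tau)$ be the maximum, and let $I(\tau)$ be the mutual
information of some $\tau$-optimal coupling. The function $\Phi$ is a maximum of
affine functions with slopes in $[-\log|\mathcal L|,0]$. So it is convex and
Lipschitz, and $-I(\tau)$ is a subgradient at $\tau$. The independent coupling
and the Gibbs variational principle give
\[
0\le\Phi(\tau)\le\tau\log\sum_l\rho(l)\,\E e^{\la X,v_l\ra/\tau}.
\]
The right hand side tends to $0$ as $\tau\to\infty$, since $\mu$ is centered.
Hence
\begin{equation}\label{int}
\int_0^\infty I(\tau)\,d\tau=\Phi(0)=\max_{X\sim\mu,\ L\sim\rho}\E\la X,v_L\ra .
\end{equation}

The next lemma is a Lagrangian form of \cite[Proposition 2.2]{Z}, and the proof
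is Zhang's. He credits the resampling step to \cite{HWW}.

\begin{lemma}\label{stab}
Let $\tau>0$ and $0<\alpha<1$. Let $I_0$ be the mutual information of an
$\alpha\tau$-optimal coupling of $\mu$ and $\rho$, and let $I_1$ be that of a
$\tau$-optimal coupling of $\nu$ and $\rho$. Then
\[
I_1\le(1-\alpha)I_0+\alpha\big(I_1+H(\nu|\mu)\big).
\]
\end{lemma}

\pf{Proof} Put $D=H(\nu|\mu)$. Realize the two couplings as $(X_0,L)$ and
$(X_1,L)$ with the same $L$, and for each value of $L$ couple $X_0$ and $X_1$ as
in (\ref{dc}). Averaged over $L$, the entropies relative to $\mu$ of the
conditional laws of $X_0$ and $X_1$ are $I_0$ and $I_1+D$. Therefore
$Z=(1-\theta)X_0+\theta X_1$ satisfies
\[
I(L;Z)\le\eta:=(1-\theta)I_0+\theta(I_1+D).
\]
Draw $L'$ from the conditional law of $L$ given $Z$, independently of
$(X_0,X_1)$ given $Z$. Then $(Z,L')$ has the law of $(Z,L)$, and by data
processing $I(L';X_i)\le\eta$ for $i=0,1$. Comparing $(X_i,L')$ with the optimal
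couplings we get
\begin{align*}
0=\E\la Z,v_{L'}-v_L\ra
&=(1-\theta)\E\la X_0,v_{L'}-v_L\ra+\theta\,\E\la X_1,v_{L'}-v_L\ra\\
&\le(1-\theta)\alpha\tau(\eta-I_0)+\theta\tau(\eta-I_1).
\end{align*}
Here $\eta-I_0=\theta(I_1+D-I_0)$. Dividing by $\theta\tau$ and letting
$\theta\to0$ gives $0\le\alpha(I_1+D-I_0)+I_0-I_1$. \qed

\pf{Proof of Lemma \ref{key}} Let $\mu$ be the law of $X$ and
$\rho=\rho_1\otimes\cdots\otimes\rho_r$ the law of $L$. Fix $\tau>0$. From now on
let $(X,L)$ be a $\tau$-optimal coupling of $\mu$ and $\rho$, and put
$I(\tau)=I(L;X)$. Write $L^j=(L_i)_{i\ne j}$. By the chain rule,
\begin{equation}\label{chain}
I(\tau)=I(L^j;X)+I(L_j;X\,|\,L^j).
\end{equation}

Condition on a value $L^j=l$ of positive probability. Then $L_j$ has law
$\rho_j$, and $X$ has a law $\nu_l$ with bounded density with respect to $\mu$.
This conditional coupling of $\nu_l$ and $\rho_j$ is $\tau$-optimal for the
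vectors $(v_{(l,l_j)})_{l_j\in\mathcal L_j}$. Otherwise we could replace it by a
better one. That would change neither the law of $(L^j,X)$ nor the law of $L$,
and by (\ref{chain}) it would improve the coupling $(X,L)$.

Let $h_{j,l}(\tau)$ be the mutual information of a $\tau$-optimal coupling of
$\mu$ and $\rho_j$ for the same vectors, and let $h_j(\tau)$ be its average over
$l$ with respect to $\bigotimes_{i\ne j}\rho_i$. By (\ref{int}),
\[
\int_0^\infty h_j(\tau)\,d\tau\le w_j .
\]
Apply Lemma~\ref{stab} to each $\nu_l$ and average over $l$. The average of
$H(\nu_l|\mu)$ is $I(L^j;X)$, so (\ref{chain}) yields
\begin{equation}\label{one}
I(L_j;X\,|\,L^j)\le(1-\alpha_j)h_j(\alpha_j\tau)+\alpha_jI(\tau).
\end{equation}
On the other hand, since $L_1,\ldots,L_r$ are independent,
\[
I(\tau)=\sum_jI(L_j;X,L_1,\ldots,L_{j-1})\le\sum_jI(L_j;X,L^j)
=\sum_jI(L_j;X\,|\,L^j).
\]
Together with (\ref{one}) this gives
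\[
\Big(1-\sum_j\alpha_j\Big)I(\tau)\le\sum_j(1-\alpha_j)h_j(\alpha_j\tau).
\]
Integrate over $\tau$ and use (\ref{int}) once more. \qed

\pf{Proof of Theorem \ref{group}} The lower bound is clear. For the upper bound
we may assume that $T$ is finite. Given $\eta>0$, choose a finite $G_0\subset G$
and a Borel map $q\colon G\to G_0$ with $\|q(g)-g\|\le\eta$ in the operator norm.
Let $(g_0,t_0)$ be a Borel function of $X$ which maximizes $\la gX,t\ra$ over
$G_0\times T$.

Let $U$ be Haar distributed on $G$ and independent of $X$. Put $X'=UX$ and
$g_1=g_0U^{-1}$. Then $X'$ has the law of $X$, and $g_1X'=g_0X$. Conditionally on
$X$, the element $g_1$ is Haar distributed. So $q(g_1)$ and $t_0$ are
independent. Moreover,
\[
\E\sup_{g\in G,\,t\in T}\la gX,t\ra\le\E\la q(g_1)X',t_0\ra+2\eta R(T)\,\E|X| .
\]
Apply Lemma~\ref{key} to $X'$, the vectors $v_{(g,t)}=g^{\top}t$ and the index
$(q(g_1),t_0)$. The two widths $w_j$ are at most $B$ and $A$, the latter by
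invariance. Let $\eta\to0$. The weights $1/3,1/3$ give the constant $6$. The
weights $1-\eps$ and $\eps^2$, in either order, give the coefficients
$(1-\eps)^{-2}$ and $(1+\eps)\eps^{-3}$. \qed

The ball $B_{E^*}$ is not a single orbit of the permutation group, but we shall
see that $n^3$ orbits suffice. The next lemma pays for the union bound over them.

\begin{lemma}\label{weak}
Let $\xi=(\xi_1,\ldots,\xi_n)$ be an exchangeable log-concave vector with
$\E\xi_i\xi_j\le0$ for $i\neq j$. Then for every symmetric norm $E$ and
$s\in B_{E^*}$,
\[
\|\la\xi,s\ra\|_{\log(en)}\le C\,\E\|\xi\|_E .
\]
\end{lemma}

\pf{Proof} By (\ref{borell}) we may assume that $n$ is large. For
$\theta\in\R^n$,
\begin{equation}\label{var}
\E\la\xi,\theta\ra^2=(\E\xi_1^2-\E\xi_1\xi_2)|\theta|^2
+\E\xi_1\xi_2\Big(\sum_i\theta_i\Big)^2\le2|\theta|^2\,\E\xi_1^2 .
\end{equation}
We first show that
\begin{equation}\label{max}
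\|\xi_1\|_{\log(en)}\le Cw,\qquad\mbox{where } w=\E\max_i|\xi_i| .
\end{equation}
Let $l=\lceil\sqrt n\rceil$ and $M=l^{-1}\sum_{i\le l}\xi_i^*$. Then $\E M\le w$,
and $M$ is a supremum of forms $\la\xi,\theta\ra$ with $|\theta|=l^{-1/2}$. By
(\ref{zhang}), (\ref{borell}) and (\ref{var}),
\[
\|M\|_{\sqrt l}\le w+C\|\xi_1\|_2\le C_1w .
\]
If $M\le eC_1w$, fewer than $l$ of the $|\xi_i|$ exceed $eC_1w$. By
exchangeability and Markov's inequality,
\[
\PP(|\xi_1|>eC_1w)\le l/n+e^{-\sqrt l}\le n^{-1/4}.
\]
Now (\ref{max}) follows from (\ref{borell}), which also gives it for bounded $n$.

Let $k=\lfloor\sqrt n\rfloor$ and write $s=s'+s''$, where $s'$ retains the $k$
coordinates of largest modulus. Take $k$ permutations $s^1,\ldots,s^k$ of $s'$
with disjoint supports. The vector $(\la\xi,s^j\ra)_{j\le k}$ satisfies the
hypotheses of the lemma, and its coordinates are bounded in modulus by
$\|\xi\|_E$. So (\ref{max}) and (\ref{borell}) give
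$\|\la\xi,s'\ra\|_{\log(en)}\le C\,\E\|\xi\|_E$. Finally,
$|s''|\le k^{-1/2}\sum_i|s_i|$, whence
\[
\|\la\xi,s''\ra\|_{\log(en)}\le C\frac{\log(en)}{\sqrt k}\sum_i|s_i|\,\E|\xi_1|
\le C\,\E\sum_i|s_i\xi_i|\le C\,\E\|\xi\|_E .
\]
\qed

\pf{Proof of Theorem \ref{chevet}} The lower bounds are clear. By (\ref{zhang})
it is enough to bound the expectation. We may assume that $T=-T$ and
$\|e_1\|_E=1$.

{\it Removing the mean row.} Let $Q$ be the orthogonal projection onto the
constant vectors of $\R^n$. It is an average of permutations, so it is a
contraction of $E$ and of $E^*$. We have $\|Qy\|_E=|\la y,s_0\ra|$ for some fixed
$s_0\in B_{E^*}$, and therefore $\E\|Q\Gamma\|_{T,E}\le b$. The matrix
$\Gamma-Q\Gamma$ is log-concave and centered, its rows are exchangeable, and its
parameters (\ref{ab}) are at most $2a$ and $2b$. So we may assume that $\Gamma$
is centered and that its rows sum to zero. Then each $\Gamma t$ satisfies the
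hypotheses of Lemma~\ref{weak}, and
\begin{equation}\label{sig}
\sigma(\log(en))\le Ca .
\end{equation}

{\it Reduction to few orbits.} Let $m=\lfloor\log_2n\rfloor$. For $s\in B_{E^*}$
define its profile $z\in\R^n$ as follows: if $2^j\le i<2^{j+1}$, then $z_i$ is the
smallest integer power of $2$ which is at least $\max(s^*_{2^j},1/n)$. Then $z$
is non-increasing and
\[
s_i^*\le z_i\le2s^*_{\lceil i/2\rceil}+2/n ,
\]
so $\|z\|_{E^*}\le6$. A profile is determined by a non-increasing sequence of
length $m+1$ with values in $\{1,2^{-1},\ldots,2^{-m}\}$. Hence there are at most
$\binom{2m+1}{m}\le n^2$ profiles. For a profile $z$ and $k\le n$ put
\[
M_{z,k}=\max_\pi\,\sup_{t\in T}\sum_{i\le k}z_i\la Y_{\pi(i)},t\ra ,
\]
where $\pi$ runs over all permutations. For $y\in\R^n$, with positive and
negative parts $y_\pm$,
\[
\|y\|_E\le\max_z\sum_iz_iy_i^*
\le\max_z\Big(\sum_iz_i(y_+)_i^*+\sum_iz_i(y_-)_i^*\Big).
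\]
Since $T=-T$, it follows that $\|\Gamma\|_{T,E}\le2\max_{z,k}M_{z,k}$.

{\it One orbit.} Apply Theorem~\ref{group} to $X=\Gamma$, the group of row
permutations, and the set of matrices $(z_1,\ldots,z_k,0,\ldots,0)\otimes t$,
$t\in T$. Here $A\le6b$ and $B\le6a$, so $\E M_{z,k}\le36(a+b)$. For
$p=\log(en)$, (\ref{zhang}) and (\ref{sig}) give $\|M_{z,k}\|_p\le C(a+b)$.
Therefore
\[
\E\max_{z,k}M_{z,k}\le n^{3/p}\max_{z,k}\|M_{z,k}\|_p\le Ce^3(a+b).
\]
\qed

\pf{Proof of Corollary \ref{iso}} Let $\xi$ be an isotropic log-concave vector in
$\R^n$ and put $M=n^{-1}\sum_ie^{c|\xi_i|}$. By (\ref{borell}), $\E M\le2$ for a
suitable $c$. Since
\[
c\,\xi_i^*\le\log(nM/i)\le(1+\log M)\log(en/i),
\]
every symmetric norm satisfies
\begin{equation}\label{ord}
\E\|\xi\|_E\le C\|\mathbf l_n\|_E .
\end{equation}
For unit vectors $t$ and $s$, both $\Gamma t$ and $\Gamma^\top s$ are isotropic
and log-concave. So Theorem~\ref{chevet} gives the second assertion. For the
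first take $\|\cdot\|_E=|\cdot|_{(k)}$. Then
$\|\mathbf l_n\|_E\le C\sqrt k\log(en/k)$. Also $B_{E^*}$ is the convex hull of
the $k$-sparse unit vectors, so $b=\omega_k(T)$ by exchangeability. \qed

\pf{Proof of Theorem \ref{rip}} The converse follows from
$\E\sup_{t\in T}|\Gamma t|\ge\omega_n(T)$. For the main assertion it suffices, by
Markov's inequality, to prove
\begin{equation}\label{goal}
\|n\delta_T\|_W\le C(\sqrt n\,W+W^2).
\end{equation}
By isotropy and (\ref{borell}), $\|\la\Gamma u,s\ra\|_p\le Cp|u||s|$ for all
$u,s$. If $W^2>n/2$, Theorem~\ref{chevet} with the Euclidean norm gives
$\|\sup_{t\in T}|\Gamma t|\|_{2W}\le CW$, and (\ref{goal}) follows. So assume that
$W^2\le n/2$. Let $j_0$ be the least integer with $2^{j_0}\ge W^2$, and let
$J=\lfloor\log_2n\rfloor$. Then $0\le j_0\le J$.

{\it Step 1: the coordinates of $\Gamma u$.} Let
$V=\{t\pm t'\colon t,t'\in T\cup\{0\}\}$ and $\lambda_k=\sqrt k\log(en/k)$. For
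$k=2^j$ with $j_0\le j\le J$ put
\[
Z_k=\sup_{u\in V}\frac{|\Gamma u|_{(k)}}{W+\lambda_k|u|},\qquad Z=\max_kZ_k .
\]
Apply Theorem~\ref{chevet} to the set $\{u/(W+\lambda_k|u|)\colon u\in V\}$ and
the norm $|\cdot|_{(k)}$. Here $a\le C$ by (\ref{ord}),
$b\le2\omega_n(T)/W\le2$, and $\sigma(p)\le Cp/\sqrt k$. Thus
$\|Z_k\|_{4\sqrt k}\le C_1$. Since $\sqrt k\ge W$, for $x\ge1$ we get
\[
\PP(Z>eC_1x)\le\sum_k(ex)^{-4\sqrt k}\le x^{-4W},
\]
and so $\|Z\|_{2W}\le C$. The definition of $Z$ gives
\[
(\Gamma u)_i^*\le CZ\big(W/\sqrt i+|u|\log(en/i)\big)
\qquad\mbox{for } u\in V,\ i\ge2^{j_0}.
\]
As $\lambda_k\le C(nk)^{1/4}$, we conclude that for all $u\in V$ and all $k$ as
above,
\begin{equation}\label{prof}
|\Gamma u|_{(k)}+\Big(k\sum_{i>k}\big((\Gamma u)_i^*\big)^4\Big)^{1/4}
\le CZ\big(W+(nk)^{1/4}|u|\big).
\end{equation}

{\it Step 2: nets.} For a finite $T'\subset T$ let
$w(T')=\E\max_{t\in T'}\la g_N,t\ra$, where $g_d$ denotes a standard Gaussian
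vector in $\R^d$ independent of $\Gamma$. We claim that $w(T')\le CW$ whenever
$|T'|\le e^n+1$.

For a unit vector $u$, the coordinates of $\Gamma u$ are independent with
densities bounded by an absolute constant. By the volume of the Euclidean ball,
$\PP(|\Gamma u|\le c\sqrt n)\le e^{-3n}$ for a suitable $c$. So with probability
at least $1/2$ we have $|\Gamma t-\Gamma t'|\ge c\sqrt n\,|t-t'|$ for all
$t,t'\in T'$. The Sudakov--Fernique inequality, applied conditionally on
$\Gamma$, now gives
\[
\frac c2\sqrt n\,w(T')\le\E\sup_{t\in T}|\la\Gamma t,g_n\ra|
\le\omega_n(T)\,\E|g_n|\le W\sqrt n ,
\]
which proves the claim.

Let $T'$ be a maximal $C_2W/\sqrt n$-separated subset of $T$. If $C_2$ is large
enough, Sudakov's minoration and the claim show that $|T'|\le e^n$. Hence
$w(T')\le CW$. By Talagrand's majorizing measure theorem \cite{T}, there are sets
$T_j\subset T'$ with $|T_j|\le2^{2^j}$ and
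$\sum_{j\ge0}2^{j/2}\,\mathrm{dist}(t,T_j)\le Cw(T')$ for all $t\in T'$. For
$t\in T$ and $j_0\le j\le J$ let $\pi_jt$ be a nearest point of $T_j$, and put
$\pi_{j_0-1}t=0$ and $\pi_{J+1}t=t$. Write
\[
u_j=\pi_jt-\pi_{j-1}t,\qquad v_j=\pi_jt+\pi_{j-1}t .
\]
These vectors lie in $V$, and $|v_j|\le2$. Since
$\mathrm{dist}(t,T')\le C_2W/\sqrt n$ and $2^{j_0}\le2W^2$,
\begin{equation}\label{gam}
\sum_{j=j_0}^{J+1}2^{j/2}|u_j|\le CW\qquad\mbox{for every }t\in T .
\end{equation}

{\it Step 3: chaining.} This step follows the scheme of Mendelson and Paouris
\cite{MP}. Let $\eps_i$ be independent random signs, independent of $\Gamma$. By
symmetrization $\|n\delta_T\|_W\le2\|S\|_W$, where
\[
S=\sup_{t\in T}\Big|\sum_i\eps_i\la Y_i,t\ra^2\Big|
=\sup_{t\in T}\Big|\sum_{j=j_0}^{J+1}\sum_i\eps_i(\Gamma u_j)_i(\Gamma v_j)_i\Big| .
\]
Condition on $\Gamma$. Fix $j\le J$ and $x\ge4$, and put $k=2^j$. Set aside the
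indices of the $k$ largest coordinates, in modulus, of $\Gamma u_j$ and of
$\Gamma v_j$. Apply the Cauchy--Schwarz inequality to those and Hoeffding's
inequality to the others. By (\ref{prof}) and $W\le(nk)^{1/4}$, with probability
at least $1-2e^{-x^2k/2}$,
\begin{equation}\label{link}
\Big|\sum_i\eps_i(\Gamma u_j)_i(\Gamma v_j)_i\Big|
\le CxZ^2\big((nk)^{1/4}W+\sqrt{nk}\,|u_j|\big).
\end{equation}
For $j=J+1$ the same bound always holds, by the Cauchy--Schwarz inequality and
(\ref{prof}), because $|y|\le\sqrt2\,|y|_{(2^J)}$.

At level $j\le J$ there are at most $4^k$ pairs $(u_j,v_j)$. So (\ref{link})
holds for all $t$ and $j$ outside an event of conditional probability at most
$e^{-x^2W^2/4}$. Summing over $j$ and using (\ref{gam}), we get
$S\le CxZ^2\sqrt n\,W$ outside this event. Integrating in $x$, and then over
$\Gamma$, gives
\[
\|S\|_W\le C\sqrt n\,W\,\|Z\|_{2W}^2\le C\sqrt n\,W ,
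\]
which proves (\ref{goal}). \qed

\end{document}
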